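\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}

\title[Essential conformal structures]{Essential conformal structures of signature $(2,q)$ on manifolds with finite fundamental group}
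\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lichnerowicz conjecture for compact real analytic manifolds of signature $(2,q)$, $q\ge 2$, with finite fundamental group: if the conformal group is essential, then the universal cover is conformally equivalent to the Einstein universe $S^2\times S^q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The pseudo-Riemannian Lichnerowicz conjecture, formulated as a question by D'Ambra and Gromov \cite[p.~96]{DG}, says that a compact pseudo-Riemannian manifold is conformally flat unless its conformal group preserves a metric in the conformal class. The idea behind it is that a group which shrinks volume should force the invariant curvature to vanish. For Riemannian metrics it is a theorem of Ferrand and Obata \cite{Ferrand,Obata}.

In every signature $(p,q)$ with $2\le p\le q$, Frances \cite{Frances} found real analytic counterexamples. They are Hopf manifolds, diffeomorphic to $S^1\times S^{p+q-1}$, and their construction depends on the infinite fundamental group. This leaves the conjecture for manifolds with finite fundamental group. Melnick and Pecastaing \cite{MP} proved that case for real analytic Lorentzian metrics. When $p\ge2$, the positive results in the literature that we know of assume that the group is large. For instance, it is simple of maximal real rank in \cite{BN,FZ}, nilpotent of maximal degree in \cite{FM}, and semisimple and transitive in \cite{BDZ}.

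Here we settle the real analytic case with finite fundamental group in signature $(2,q)$, for every $q\ge2$ and with no hypothesis on the group.

\section{Main results}

Manifolds are connected, and analytic means real analytic. A conformal structure is \emph{essential} if its conformal group preserves no metric in the conformal class. The \emph{Einstein universe} of signature $(2,q)$ is the space $S^2\times S^q$ of null rays in $\R^{3,q+1}$, with the conformal class of $-g_{S^2}\oplus g_{S^q}$. It is conformally flat and essential, with conformal group $O(3,q+1)$.

\begin{theorem}\label{thm:main}
Let $M$ be a compact analytic pseudo-Riemannian manifold of signature $(2,q)$, $q\ge2$, with finite fundamental group. If its conformal structure is essential, then $M$ is conformally flat, and its universal cover is conformally equivalent to $S^2\times S^q$.
\end{theorem}

Most of the work goes into a statement about abelian groups.

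\begin{theorem}\label{thm:abelian}
Let $M$ be a compact, simply connected, analytic pseudo-Riemannian manifold of dimension at least $3$ and signature $(p,q)$, with $p\le q$ and $p\le 2$. If $M$ is not conformally flat, then every connected abelian group of conformal transformations of $M$ preserves a metric in the conformal class.
\end{theorem}

Only the case $p=2$ is new, although the proof does not distinguish it from the cases $p\le1$ covered by \cite{Ferrand,Obata,MP}. In Lorentzian signature, Melnick and Pecastaing show that the conformal group is compact. That fails for $p=2$, even for isometry groups: D'Ambra \cite{DAmbra} constructed an analytic metric of signature $(2,7)$ on $S^3\times S^3\times S^3$ with noncompact isometry group.

Theorem~\ref{thm:main} leads to a complete list.

\begin{theorem}\label{thm:list}
Let $q\ge 2$. Up to conformal equivalence, the essential compact analytic manifolds of signature $(2,q)$ with finite fundamental group are the quotients $(S^2\times S^q)/\Gamma$, where $\Gamma\subset O(3)\times O(q+1)$ is a finite group which acts freely and whose representations $\R^3$ and $\R^{q+1}$ have a common irreducible summand.
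\end{theorem}

Our method comes from the work of Dumitrescu and McKay \cite[Proposition~2]{DM} on complex manifolds of algebraic dimension zero. They juxtapose a rigid geometric structure with its own Killing fields, which are global by simple connectivity, and obtain an abelian algebra whose orbits are as large as the meromorphic functions allow \cite{Dumitrescu}. They then study the closed meromorphic $1$-forms dual to this algebra. The periods of these forms around the boundary of the open orbit generate a torus action. We follow the same plan on each noncompact generic orbit of a real abelian group. The residues of the dual forms turn out to be conformal vector fields whose eigenvalues on the tractor bundle are rational, hence constant. So they split that bundle over the whole manifold, and we play this splitting against simple connectivity. Juxtaposition goes back to Gromov \cite{Gromov} and D'Ambra \cite{DAmbra}, and the reduction to a maximal abelian subgroup is also the first step of \cite{MP}.

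Section~\ref{sec:prelim} collects the tools from conformal geometry and produces meromorphic first integrals. Section~\ref{sec:residues} studies the residues, in any signature. Section~\ref{sec:two} proves Theorem~\ref{thm:abelian} through a series of lemmas and then derives Theorem~\ref{thm:main}. Theorem~\ref{thm:list} is proved in Section~\ref{sec:quotients}, and Section~\ref{sec:conclusion} discusses the hypotheses.

\section{Conformal geometry on simply connected manifolds}\label{sec:prelim}

Until further notice, $M$ is a compact, simply connected, analytic pseudo-Riemannian manifold of dimension $n=p+q\ge3$ which is \emph{not conformally flat}. Let $G$ be its conformal group and $\fg$ its Lie algebra of conformal vector fields. These maps and fields are analytic. We use two facts about rigid geometric structures.
\begin{enumerate}
\item[(R1)] A conformal vector field on a connected open subset of $M$ extends to $M$ \cite{Amores,Gromov}.
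\item[(R2)] The group $G$, the centralizer in $G$ of a maximal abelian subalgebra of $\fg$, and the stabilizers of points in these groups all have finitely many components \cite[3.5.B, 3.5.C]{Gromov}; see also \cite[\S2.1]{MP}.
\end{enumerate}

We recall the standard \emph{tractor bundle} $\cT$ from \cite{BEG,CS}. It has a metric $\langle\,,\rangle$ of signature $(p+1,q+1)$, a metric connection $\nabla$, and an oriented null line subbundle $\cL$. The curvature $\kappa$ of $\nabla$ vanishes only if $M$ is conformally flat. The points $\ell$ of the bundle $\cC\subset\cL$ of positive vectors correspond to the inner products $g_\ell$ in the conformal class, with $g_{t\ell}=t^2g_\ell$. The covariant derivative of the tautological section identifies $T_\ell\cC$ with $\cL_x^\perp$, and so identifies $(T_xM,g_\ell)$ isometrically with $\cL_x^\perp/\cL_x$. In particular
\[
T^*M\cong\cL\otimes(\cL^\perp/\cL)\cong\cL\wedge\cL^\perp .
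\]
The group $G$ acts on $\cT$ and preserves these data. Fix an analytic metric $g$ in the conformal class, and define the \emph{conformal factor} $\lambda>0$ of $b\in G$ by $b^*g=\lambda^2g$. Then $b$ multiplies lengths in $\cL$ by $\lambda^{-1}$. Its action on $\cT_x$ is a rational expression in $db$, $\lambda$ and $d\lambda$ at $x$.

A \emph{tractor of degree $\delta$} is an analytic section $w$ of the pullback of some $\cT^{\otimes k}$ to $\cC$, with $w(t\ell)=t^\delta w(\ell)$. We use the metric to view its values as multilinear forms. The Thomas operator $\D$ \cite{BEG} is a conformally invariant differential operator. It sends $w$ to a tractor of degree $\delta-1$ with values in $\cT^{\otimes(k+1)}$, and
\begin{equation}\label{eq:D}
(\D w)(v,\cdots)=(n+2\delta-2)\nabla_vw\qquad\text{for }v\in\cL^\perp .
\end{equation}
Note that $\nabla_\ell w=\delta w$.

Each $Z\in\fg$ defines a skew endomorphism $s_Z$ of $\cT$, linear in $Z$, by
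\[
s_Zv=\frac{\nabla}{dt}\Big|_{t=0}\exp(tZ)v .
\]
It is invariant under every conformal map that preserves $Z$.

\begin{proposition}\label{prop:negative}
There is a nonzero $G$-invariant tractor of degree $-1$ with values in $\cT^{\otimes7}$.
\end{proposition}

\begin{proof}
Using $T^*M\cong\cL\wedge\cL^\perp$, view $\kappa$ as a tractor of degree $0$ with values in $\cT^{\otimes6}$. We show that $\D\kappa\ne0$. Otherwise $\nabla\kappa=0$ by \eqref{eq:D}. We have $\ell\wedge\kappa=0$, where the wedge is taken with the first two slots. Differentiating gives $v\wedge\kappa=0$ for all $v\in\cL^\perp$. The vectors whose wedge with a nonzero bivector vanishes span at most a plane. So $\kappa=0$, contrary to our assumption.
\end{proof}

A function is \emph{meromorphic} if it is locally a quotient of analytic functions. The next statement is the real form of the theorem of Dumitrescu \cite{Dumitrescu} on which \cite{DM} rests, and the argument is his.

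\begin{proposition}\label{prop:integrals}
Let $\fz$ be the centralizer in $\fg$ of a subspace $\fb$, and let $n-r$ be the maximal dimension of its orbits. There are $\fz$-invariant meromorphic functions $f_1,\dots,f_r$ on $M$ whose differentials are generically independent.
\end{proposition}

\begin{proof}
Let $B\to M$ be a component of the conformal Cartan bundle, and $P$ its structure group. Take the curvature, the fields of a basis of $\fb$, and their derivatives up to a large order. They form a $P$-equivariant, $\fz$-invariant analytic map $\Phi$ from $B$ to a finite dimensional algebraic representation of $P$. Gromov's Frobenius theorem \cite[1.6]{Gromov} (see \cite{Pecastaing} for this form) says that, on a dense open set, $\ker d\Phi$ consists of the values of the lifts of local conformal fields commuting with $\fb$. By (R1), these fields belong to $\fz$.

The Zariski closure of $\Phi(B)$ is irreducible. By Rosenlicht's theorem \cite{Rosenlicht}, its generic orbits under the complexification of $P$ are separated by finitely many invariant rational functions, which we can take with real coefficients. Their compositions with $\Phi$ are $\fz$-invariant meromorphic functions on $M$. At a generic point, their differentials all annihilate a vector exactly when that vector has a lift in $\ker d\Phi$, that is, when it is tangent to the $\fz$-orbit. So $r$ of them are generically independent.
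\end{proof}

\section{Residues of abelian groups of conformal transformations}\label{sec:residues}

Let $\fa\subset\fg$ be a maximal abelian subalgebra, and let $A=\exp\fa$. From now on, \emph{invariant} means invariant under $\fa$. Since $\fa$ is its own centralizer, Proposition~\ref{prop:integrals} gives invariant meromorphic functions $f_1,\dots,f_r$. Pick generically independent fields $Z_1,\dots,Z_m\in\fa$, where $m=n-r$.

Consider the ideal of coefficients of $Z_1\wedge\dots\wedge Z_m$ and, for each $i$, the ideal generated locally by a coprime numerator and denominator of $f_i$. Their product is an invariant coherent ideal. Canonical principalization \cite{BM} gives a composition $M'\to M$ of blowings-up with smooth centers, after which this ideal is locally generated by a monomial. Its zero set $\Delta\subset M'$ is a normal crossings divisor, off which the map is an isomorphism onto its image. As the construction is canonical, $A$ acts on $M'$ and preserves $\Delta$. The functions $f_i$ become an analytic map $f\colon M'\to(\R P^1)^r$.

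Call $c$ \emph{generic} if it is a regular value of $f$ and of the restriction of $f$ to each stratum of $\Delta$. Generic values form an open set of full measure. Over this set, the compact fibers $M'_c$, with their normal crossings divisors $\Delta\cap M'_c$, form a locally trivial family. There $Z_1\wedge\dots\wedge Z_m$ is a section of the line bundle $\Lambda^m\ker df$. It divides a local monomial equation of $\Delta$, as we see by pushing it forward to $M$. It vanishes on $\Delta$, because the $Z_i$ are tangent to $\Delta\cap M'_c$. Therefore the components of $M'_c\setminus\Delta$ are $A$-orbits, which we call the \emph{generic orbits}. Their union is dense in $M$. The forms dual to the $Z_i$ make up an $\fa$-valued $1$-form
\[
\eta=\sum\eta^i\otimes Z_i
\]
along the fibers. It is closed and meromorphic, with monomial denominators.

If $a\in A$ fixes a point $x$ of a generic orbit $O$, then it acts trivially on $T_xO$ and on $T_xM/T_xO$. Hence
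\begin{equation}\label{eq:unipotent}
\text{$a$ has conformal factor $1$ at $x$ and acts unipotently on $\cT_x$.}
\end{equation}

\emph{For the rest of this section, suppose that some generic orbit is not compact.}

Let $O$ be such an orbit. A \emph{face} of $O$ is a component of the smooth part of its boundary in $M'_c$, together with a side on which $O$ lies. Near a point of a face, take a small box of analytic coordinates $(t,z,f)$ on $M'$, with $\Delta=\{t=0\}$ and with $t>0$ on the given side. The part $t>0$ of the box is a \emph{collar}; we view it as an open subset of $M$. Termwise integration shows that, along the fibers in a collar, $\eta=d\xi$ with
\[
\xi=\xi_0(t,z,f)+R(f)\log t,
\]
where $t^k\xi_0$ is analytic in the box for some $k$. Put $\psi_u(t,z,f)=(ut,z,f)$ for $0\le u\le1$. For $x$ in the collar and $u>0$,
\begin{equation}\label{eq:psi}
\psi_u(x)=\exp\bigl(Q(u,x)+R(f(x))\log u\bigr)x,\qquad Q(u,x)=\xi_0(\psi_ux)-\xi_0(x).
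\end{equation}
The analytic path $\gamma(u)=\psi_u(x)$ in $M$, $0\le u\le 1$, is the \emph{arc from $x$}. The function $Q$ is meromorphic in $u$. Its coefficients of negative powers of $u$ are elements of $\fa$, the \emph{polar coefficients} of the arc.

\begin{lemma}\label{lem:residue}
Each collar has a \emph{residue}: an element $V\in\fa$ which agrees with the field $R(f(x))$ at every point $x$ of the collar. For fixed $x$, put
\[
\zeta(u)=Q(u,x)+V\log u,\qquad b(u)=\exp\zeta(u).
\]
Then $b(1)=1$, $b(u)x=\gamma(u)$, and the Taylor coefficients of $b(u)$ at $x$ are meromorphic in $u$.
\end{lemma}

\begin{proof}
Let $\ev\colon\fa\to T_xM$ be evaluation. Put $N=\ev\circ\, d_x(R\circ f)$ and $J(u)=1+\ev\circ\, d_xQ$. Since $f$ is invariant, $N^2=0$ and $NJ=N$. Let $a(u)\in A$ be the group element appearing in \eqref{eq:psi} at the point $x$. Differentiating \eqref{eq:psi} at $x$ gives $d\psi_u=da(u)\,(1+N\log u)J(u)$. Hence
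\[
da(u)=C(u)(1-N\log u),
\]
where $C=d\psi_u\,J^{-1}$ is invertible and meromorphic in $u$.

The conformality of $da(u)$ is a polynomial identity in $\log u$ with meromorphic coefficients. It therefore remains true when $\log u$ is replaced by any real number $L$. So $C(u)$ and all the maps $1-LN$ preserve the metric up to scale. As $N$ is nilpotent, it is skew.

Let $V$ be the vector field on the collar whose value at each $x'$ is that of $R(f(x'))$. Its $1$-jet at $x$ differs from that of the conformal field $R(f(x))$ by $N$. Since $x$ is arbitrary, $V$ is conformal. It commutes with $\fa$ and extends to $M$ by (R1), so $V\in\fa$ by maximality.

The element $V-R(f(x'))$ of $\fa$ vanishes on the orbit of $x'$. So \eqref{eq:psi} gives
\[
b(u)x'=\exp\bigl(Q(u,x)-Q(u,x')\bigr)\psi_u(x')
\]
for $x'$ near $x$. The exponent vanishes at $x'=x$, and the chain rule gives the last assertion.
\end{proof}

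Fix a noncompact generic orbit. Choose one collar for each of its finitely many faces, all over the same small box of generic values. Call these the \emph{chosen collars}, and let $V_\nu$ be their residues. The orbits that meet them fill an open invariant set $\cU\subset M$. By local triviality, every orbit in $\cU$ meets every chosen collar, and each of its faces borders one of them.

\begin{lemma}\label{lem:maximum}
Let $O=Ax\subset\cU$ and $\Lambda=\{Z\in\fa:\exp(Z)x=x\}$. No linear form $\varphi$ on $\fa$ vanishes on $\Lambda$ and on the polar coefficients of all arcs in $O$, and satisfies $\varphi(V_\nu)>0$ for all $\nu$.
\end{lemma}

\begin{proof}
Given such a form, define $h\colon O\to\R$ by $h(\exp(Z)x)=\varphi(Z)$. Then $dh=\varphi\circ\eta$ has no zeros. Near any boundary point in $M'_c$, the orbit is a union of orthants in coordinates $t_i$ defining the branches of $\Delta$. On each orthant, termwise integration gives
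\[
h=h_0+\sum c_i\log|t_i|,
\]
with constants $c_i$ and a meromorphic function $h_0$ with monomial denominator. The hypothesis on polar coefficients says that $h_0$ has no pole along any face, so $h_0$ is analytic. The residue of $\eta$ is constant along a face. It equals one of the $V_\nu$ modulo fields vanishing on $O$, and those lie in $\Lambda$. So every $c_i$ is positive. Thus $h$ tends to $-\infty$ at the boundary of $O$ and has a maximum, a contradiction.
\end{proof}

We now measure growth along an arc from $x$. Norms come from auxiliary positive definite metrics over $M$. The symbols $\lesssim$ and $\asymp$ denote comparison up to constants as $u\to0$. A \emph{Puiseux} function is one given near $u=0$ by a convergent Laurent series, with finite polar part, in some root of $u$. If a Puiseux matrix $Y$ and its inverse are bounded, then $Y^{-1}Y'=o(1/u)$.

Let $Y(u)$ be the isometry of $\cT_x$ given by $b(u)$ followed by parallel transport back along the arc. Parallel transport is analytic up to $u=0$, so $|Y(u)v|\asymp|b(u)v|$. By Lemma~\ref{lem:residue}, $Y$ is Puiseux. Since each $s_Z$ with $Z\in\fa$ is invariant,
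\begin{equation}\label{eq:ode}
Y'=Y\,s_{\zeta'(u)}(x),\qquad Y(1)=1.
\end{equation}

\begin{lemma}\label{lem:growth}
The conformal factor of $b(u)$ at $x$ satisfies $\lambda\asymp u^d$ for some $d>0$. Moreover:
\begin{enumerate}
\item if $w$ is an invariant tractor of degree $-k$ defined near the arc, then $|b(u)w(\ell)|\lesssim u^{kd}$ for $\ell\in\cC_x$;
\item $|b(u)v|\gtrsim u^d$ for every nonzero $v\in\cT_x\otimes\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The multivector $Z_1\wedge\dots\wedge Z_m\wedge\partial_{f_1}\wedge\dots\wedge\partial_{f_r}$ is invariant and vanishes at $t=0$. So the Jacobian $\lambda^n$ tends to zero. As $\lambda$ is Puiseux, this gives $d$. We have $b(u)\ell=\lambda^{-1}\hat\ell(u)$, where $\hat\ell(u)$ stays in a compact subset of $\cC$. Hence $b(u)w(\ell)=\lambda^kw(\hat\ell(u))$, which proves (1).

For (2) we may assume that $v$ is real. The claim is clear for $v\in\cL$. If $\langle v,\ell\rangle\ne0$, it follows from $\langle bv,b\ell\rangle=\langle v,\ell\rangle$. In the remaining case, $\beta=\ell\wedge v$ is a nonzero covector with $|b\beta|\lesssim\lambda^{-1}|bv|$, so it suffices to bound $|b\beta|$ from below. If $\beta(Z)\ne0$ for some $Z\in\fa$, then $(b\beta)(Z)$ is a nonzero constant. Otherwise $b\beta=\sum c_i\,df_i$ with constants $c_i$ not all zero. We evaluate it on the vectors $\partial_{f_i}$, whose images in $TM$ are bounded.
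\end{proof}

For $x\in\cU$, let $\cH_x$ be the unital complex associative algebra generated by the $s_Z(x)$, $Z\in\fa$. Let $E_i$ be the composition factors of the $\cH_x$-module $\cT_x\otimes\C$, and put
\[
\chi_i(Z)=\frac{\tr(s_Z|E_i)}{\dim E_i}.
\]
The collection of linear forms $\chi_i$ depends only on the orbit of $x$.

\begin{lemma}\label{lem:characters}
Take any arc from $x\in\cU$, with residue $V$. If $Z$ is a polar coefficient of the arc, then $s_Z$ acts on each $E_i$ as zero. The endomorphism $s_V$ acts on $E_i$ as the scalar $\chi_i(V)$, which is rational. On $E_i$, the map $u^{-\chi_i(V)}Y(u)$ and its inverse are bounded.
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, $Y(u)\in\cH_x$. Let $Y_i$ be the map it induces on $E_i$, and let $y_i=\exp\chi_i(\zeta(u))$. Then $\det Y_i=y_i^{\dim E_i}$ is Puiseux. Its logarithmic derivative is therefore a rational multiple of $1/u$, plus $o(1/u)$. So $\chi_i$ vanishes on the polar coefficients, $\chi_i(V)$ is rational, and $|y_i|\asymp u^{\chi_i(V)}$.

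Every $H\in\cH_x$ is the value of an invariant endomorphism of $\cT\otimes\C$ over $M$, so $YHY^{-1}$ is bounded. By Burnside's theorem, $\cH_x$ maps onto $\operatorname{End}E_i$. Thus conjugation by $Y_i$ is bounded. Since $Y_i/y_i$ has determinant $1$, it is bounded together with its inverse. Its logarithmic derivative $s_{\zeta'}-\chi_i(\zeta')$ is then $o(1/u)$ on $E_i$, which gives the remaining assertions.
\end{proof}

Let $\fr\subset\fa$ be the span of the $V_\nu$.

\begin{lemma}\label{lem:splitting}
There is an invariant analytic splitting $\cT=\bigoplus\cT_\alpha$ over $M$, indexed by a finite symmetric subset of $\fr^*$, with the following properties.
\begin{enumerate}
\item $\cT_\alpha\perp\cT_\beta$ unless $\alpha+\beta=0$.
\item At $x\in\cU$, the projection $\pi_\alpha$ onto $\cT_\alpha$ lies in $\cH_x$. It acts on $E_i$ as $1$ if $\chi_i|_\fr=\alpha$, and as $0$ otherwise.
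\item Along the arc from a point $x$ of the chosen collar with residue $V_\nu$, every nonzero $w\in(\cT_{\alpha_1}\otimes\dots\otimes\cT_{\alpha_l})_x$ satisfies $|b(u)w|\gtrsim u^{(\alpha_1+\dots+\alpha_l)(V_\nu)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:characters}, at $x\in\cU$ we have
\[
\det\Bigl(\tau-\sum t_\nu s_{V_\nu}\Bigr)=\prod_i\Bigl(\tau-\sum t_\nu\chi_i(V_\nu)\Bigr)^{\dim E_i}.
\]
This polynomial in $\tau$ and the $t_\nu$ has rational coefficients. So it is locally constant on $\cU$, and constant on $M$ by analyticity. Let the $\alpha$ be the restrictions $\chi_i|_\fr$. Choose $V_0\in\fr$ on which they take distinct values, and let $\cT_\alpha$ be the generalized eigenbundle of $s_{V_0}$ for the eigenvalue $\alpha(V_0)$. Symmetry and (1) hold because the $s_Z$ are skew. Property (2) holds because $\pi_\alpha$ is a polynomial in $s_{V_0}$.

A composition series induces a filtration of $(\cT_x\otimes\C)^{\otimes l}$ with quotients $E_{i_1}\otimes\dots\otimes E_{i_l}$. Take the smallest term containing $w$, so that $w$ has nonzero image in the corresponding quotient. Since $\pi_{\alpha_1}\otimes\dots\otimes\pi_{\alpha_l}$ fixes $w$, that quotient has $\chi_{i_k}|_\fr=\alpha_k$ for each $k$. Now (3) follows from Lemma~\ref{lem:characters}.
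\end{proof}

Suppose that an invariant tractor of degree $-k$, defined near such an arc, has a nonzero component in $\cT_{\alpha_1}\otimes\dots\otimes\cT_{\alpha_l}$ at $x$. Lemmas~\ref{lem:growth} and~\ref{lem:splitting} then give
\begin{equation}\label{eq:weights}
(\alpha_1+\dots+\alpha_l)(V_\nu)\ge kd .
\end{equation}
Apply this to a nonzero component of the tractor of Proposition~\ref{prop:negative}, along an orbit in $\cU$ where that component does not vanish. We obtain $\alpha_1,\dots,\alpha_7$ whose sum is positive on every $V_\nu$. Define a real line bundle
\[
\cK=\bigotimes_{k=1}^7|\det\cT_{\alpha_k}|^{1/\rk\cT_{\alpha_k}} .
\]
The group $A$ acts on $\cK$, and the connections $\pi_\alpha\nabla$ induce an invariant connection on it. Let $\Omega$ be its curvature, a closed invariant analytic $2$-form on $M$. For $\sigma\in\cK_x$ and $Z\in\fa$, the covariant derivative of $\exp(tZ)\sigma$ at $t=0$ is $\mu_x(Z)\sigma$, where
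\[
\mu(Z)=\sum_{k=1}^7\frac{\tr(\pi_{\alpha_k}s_Z)}{\rk\cT_{\alpha_k}} .
\]
The map $\mu\colon M\to\fa^*$ is analytic and invariant. Invariance of the connection and Cartan's formula give
\begin{equation}\label{eq:moment}
\iota_Z\Omega=-d\bigl(\mu(Z)\bigr).
\end{equation}
At $x\in\cU$, the trace $\tr(\pi_\alpha s_Z)$ is the sum of $(\dim E_i)\chi_i(Z)$ over the $i$ with $\chi_i|_\fr=\alpha$. So $\mu_x$ vanishes on the polar coefficients of all arcs in $Ax$, and each $\mu(V_\nu)$ is a positive constant.

\begin{lemma}\label{lem:omega}
The form $\Omega$ is not identically zero. For each $x\in\cU$ there is $T\in\fa$ such that $\iota_T\Omega=0$ at $x$ and $T$ has no zero on the closure of $Ax$ in $M$.
\end{lemma}

\begin{proof}
Let $O=Ax$, and let $\Lambda$ be as in Lemma~\ref{lem:maximum}. By \eqref{eq:unipotent}, $\exp\Lambda$ acts trivially on $\cK$ over $O$, and hence over $\overline O$.

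Suppose that $\Omega=0$. Then $\mu$ is constant. As $M$ is simply connected, $\cK$ has a nonzero parallel section, and $\exp Z$ multiplies this section by $e^{\mu(Z)}$. So $\mu$ vanishes on $\Lambda$, contradicting Lemma~\ref{lem:maximum}.

For the second assertion, note that in any collar $\mu$ is a function of $f$ alone. Along an arc in $O$, the field $\zeta'(u)$ takes the value $\gamma'(u)$ at $\gamma(u)$. By \eqref{eq:moment},
\[
\frac{\partial\mu}{\partial f_i}\bigl(\zeta'(u)\bigr)=-\Omega\bigl(\gamma'(u),\partial_{f_i}\bigr).
\]
The right side is bounded, and the linear forms $\partial\mu/\partial f_i$ are constant along $O$. So these forms vanish on the polar coefficients of all arcs in $O$, and on the $V_\nu$. Their common kernel is $\fk=\{Z\in\fa:\iota_Z\Omega_x=0\}$.

Let $\fc$ be the span of $\Lambda$. If $\mu_x$ vanished on $\fc\cap\fk$, we could add to it a linear combination of the $\partial\mu/\partial f_i$ so that the sum vanishes on $\fc$. This would contradict Lemma~\ref{lem:maximum}. So there is $T\in\fc\cap\fk$ with $\mu_x(T)\ne0$.

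If $T$ vanished at $y\in\overline O$, then $\exp(tT)$ would act on $\cK_y$ by $e^{t\mu_y(T)}=e^{t\mu_x(T)}$, which is unbounded. But $\fc$ acts on $\cK$ over $\overline O$ through the compact group $\fc/\Lambda$.
\end{proof}

\section{Abelian groups in signature \texorpdfstring{$(2,q)$}{(2,q)}}\label{sec:two}

Assume now that $p\le2$. We continue to suppose that some generic orbit is not compact, and we derive a contradiction. The first lemma excludes arcs with bounded derivative. The next four show that unbounded derivatives force a family of closed hypersurfaces with bounded curvature. The last one shows that a simply connected manifold has no such family.

\begin{lemma}\label{lem:stable}
If the derivative of $b(u)$ at $x\in\cU$ is bounded along some arc from $x$, then $\Omega_x=0$.
\end{lemma}

\begin{proof}
The derivative is meromorphic in $u$, so it has a limit $L\colon T_xM\to T_yM$, where $y=\gamma(0)$. Since $\lambda\to0$, the image of $L$ is totally isotropic, so $L$ has rank at most $2$. Invariance gives $\Omega_x=L^*\Omega_y$. It also gives $L\,T(x)=T(y)\ne0$, for $T$ as in Lemma~\ref{lem:omega}. Thus $\Omega_x$ comes from a $2$-form on $T_xM/\ker L$ with a nonzero vector in its kernel. As this space has dimension at most $2$, the form is zero.
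\end{proof}

From now on, fix one chosen collar, with residue $V$, and use only its arcs. Let
\[
j=\max_\alpha\alpha(V)>0,\qquad S=\bigoplus_{\alpha(V)=j}\cT_\alpha .
\]
The subbundle $S$ is totally isotropic, so $\rk S\le p+1\le3$.

\begin{lemma}\label{lem:top}
Along the arc from any $x$ in the collar, $\cH_x$ preserves $S_x\otimes\C$, and $j\le d$. The map $U(u)=u^{-j}Y(u)|S_x$ satisfies
\[
U^{-1}U'=\sum_{k\ge1}N_ku^{-k}+(\text{a function analytic at }0),
\]
where the sum is finite and the $N_k$ are nilpotent. Moreover:
\begin{enumerate}
\item if $\tau$ lies in a tensor power of $S_x$ or of $S_x^*$, and $U(u)\tau$ is bounded, then every $N_k$, acting as a derivation, annihilates $\tau$;
\item if $\rk S=3$ and $\Omega_x\ne0$, then some $N_k$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Z\in\fa$, the endomorphism $\pi_\alpha s_Z\pi_\beta$ is an invariant tractor of degree $0$ in $\cT_\alpha\otimes\cT_{-\beta}$. By \eqref{eq:weights}, it vanishes at $x$ unless $\alpha(V)\ge\beta(V)$. So $\cH_x$ preserves $S_x\otimes\C$. A nonzero vector $v$ in a simple submodule of $S_x\otimes\C$ has $|Yv|\asymp u^j$ by Lemma~\ref{lem:characters}. Hence $j\le d$ by Lemma~\ref{lem:growth}(2).

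By \eqref{eq:ode}, $U^{-1}U'$ is the restriction of $s_{\zeta'}-j/u$. By Lemma~\ref{lem:characters}, its coefficients $N_k$ act as zero on every composition factor of $S_x\otimes\C$, so they are nilpotent. On each of these factors, $U$ and $U^{-1}$ are bounded.

(1) Let $C$ be the smallest subspace containing $\tau$ and stable under the derivations $s_Z$, $Z\in\fa$. It is stable under $U$. The map $U$ is bounded on $C$, because $U\tau$ and all the $Us_ZU^{-1}$ are bounded. The complexified tensor power has a filtration on whose quotients $U$ and $U^{-1}$ are bounded. Intersecting this filtration with $C\otimes\C$ shows that $|\det(U|C)|\asymp1$. So $U^{-1}$ is bounded on $C$ too. Therefore $U^{-1}U'=o(1/u)$ on $C$, and every $N_k$ vanishes on $C$.

(2) Suppose that all $N_k$ vanish, so that $U$ and $U^{-1}$ are bounded. Let $S'$ be the sum of the $\cT_\alpha$ with $\alpha(V)=-j$. It is dual to $S$, so $b(u)$ has norm $\asymp u^j$ on $S_x$ and $\asymp u^{-j}$ on $S'_x$. The bundle $S\oplus S'$ has signature $(3,3)$. Since $p\le 2$, its orthogonal complement is definite, and $b(u)$ is bounded there. The derivative of $b(u)$ at $x$ is $\lambda$ times its action on $\cL^\perp/\cL$, so its norm is $\lesssim u^{d-j}\lesssim1$. Lemma~\ref{lem:stable} gives $\Omega_x=0$.
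\end{proof}

Call a connected open set $W\subset M$ \emph{admissible} if it contains the arcs, endpoints included, from all points of some nonempty open subset of the collar. For example, $M$ is admissible. By \eqref{eq:weights}, the inequality $j\le d$, and analyticity,
\begin{equation}\label{eq:top}
\begin{gathered}
\text{on an admissible set, an invariant tractor of degree $-k$}\\
\text{with values in $\cT^{\otimes k}$ takes its values in $S^{\otimes k}$.}
\end{gathered}
\end{equation}
We regard elements of $S^{\otimes k}$ as multilinear forms on $S^*=\cT/S^\perp$. We write $\bar v$ for the class of $v\in\cT$ in $S^*$.

\begin{lemma}\label{lem:jets}
Let $\rho$ be a nonconstant invariant analytic function on an admissible set $W$. Then $\bar\ell\ne0$ everywhere over $W$. There are invariant tractors $w_k$ of degree $-k$ over $W$, with values in $S^{\otimes k}$, such that
\[
w_1(\bar v)=d\rho(v),\qquad w_{k+1}(\bar v,\cdots)=\nabla_vw_k\qquad\text{for }v\in\cL^\perp .
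\]
For all $e\in S^*$ they satisfy
\begin{equation}\label{eq:euler}
\begin{gathered}
w_1(\bar\ell)=0,\qquad w_2(\bar\ell,e)=w_2(e,\bar\ell)=-w_1(e),\\
w_3(\bar\ell,e,e)=w_3(e,\bar\ell,e)=w_3(e,e,\bar\ell)=-2w_2(e,e).
\end{gathered}
\end{equation}
Along any arc contained in $W$, all the $N_i$ annihilate all the $w_k$.
\end{lemma}

\begin{proof}
Put $w_1=\D\rho/(n-2)$ and $w=w_1^{\otimes n}$. By \eqref{eq:top}, $w_1$ and all the $\D^iw$ take values in tensor powers of $S$. The factor $n+2\delta-2$ in \eqref{eq:D} is nonzero for $\delta\le-n$. So $\D^iw$ is a nonzero constant multiple of $(\D^{i+1}w)(\ell,\cdots)$. If $\bar\ell=0$ at some point, then all the $\D^iw$ vanish there. By \eqref{eq:D} and induction, they all vanish there to infinite order. This is impossible, since $w$ is analytic and nonzero.

Thus $\ell$ is nowhere orthogonal to $S$. As $S$ is isotropic, $S\cap\cL=0$, so $\cL^\perp\to S^*$ is surjective at every point.

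Suppose that $w_k$ has been constructed. Let $\sigma$ be $w$ or $w_k\otimes w$. By \eqref{eq:D} and \eqref{eq:top}, $\nabla_v\sigma$ lies in a tensor power of $S$ for $v\in\cL^\perp$, and vanishes when $\bar v=0$. By the Leibniz rule, the same holds for $\nabla_vw_k$ where $w\ne0$, and hence everywhere by continuity. This defines $w_{k+1}$.

Homogeneity gives the identities in \eqref{eq:euler} with $\bar\ell$ in the first slot. The others follow by differentiating the identities of lower order, using $\nabla_v\ell=v$. Finally, $|Uw_k|\lesssim u^{k(d-j)}$ by Lemma~\ref{lem:growth}(1), so Lemma~\ref{lem:top}(1) applies to $w_k$.
\end{proof}

\begin{lemma}\label{lem:nonconstant}
There is a nonconstant invariant analytic function on $M$.
\end{lemma}

\begin{proof}
Otherwise $\mu$ is constant, and $\iota_Z\Omega=0$ for all $Z\in\fa$ by \eqref{eq:moment}. Since $\Omega$ is closed, its pullback to the coordinate box of the collar is a form in the variables $f$ alone. Choose a point of the collar where $\Omega$ has its maximal rank, and let $y\in M$ be the endpoint of the arc from that point. The pullback has constant rank along the arc, up to and including $t=0$. So $\Omega$ has maximal rank at $y$, and therefore constant rank near $y$. This rank is at least $2$ by Lemma~\ref{lem:omega}.

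The kernel of $\Omega$ near $y$ is integrable and contains the fields of $\fa$. So on a small connected neighborhood $W$ of $y$ there are invariant analytic functions $\rho$ and $\tilde\rho$ with everywhere independent differentials. The set $W$ is admissible. Let $w_k$ and $\tilde w_k$ be the tractors of Lemma~\ref{lem:jets}, and take an arc in $W$, from a point $x$.

The linear forms $w_1$ and $\tilde w_1$ on $S_x^*$ are independent, and both vanish on $\bar\ell\ne0$. Hence $\rk S=3$, and their common kernel is $\R\bar\ell$. By Lemma~\ref{lem:top}(2), some $N=N_k$ is nonzero. It annihilates $w_1$ and $\tilde w_1$, so it acts on $S_x^*$ by $Ne=\varphi(e)\bar\ell$ for some linear form $\varphi\ne0$. It also annihilates $w_2$, so \eqref{eq:euler} gives
\[
0=w_2(Ne,e)+w_2(e,Ne)=-2\varphi(e)w_1(e)
\]
for all $e$. This is impossible.
\end{proof}

\begin{lemma}\label{lem:levels}
Let $\rho$ be a nonconstant invariant analytic function on $M$. The regular level sets of $\rho$ have uniformly bounded second fundamental forms with respect to an auxiliary Riemannian metric.
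\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:jets} with $W=M$. Where $d\rho\ne0$, let $\Pi=\ker w_1\subset S^*$. It contains $\bar\ell$, so $\rk S\ge2$. We claim that $w_2$ vanishes on $\Pi\times\Pi$. By \eqref{eq:euler}, $w_2$ vanishes on any pair of vectors of $\Pi$ one of which is $\bar\ell$. This proves the claim if $\rk S=2$.

Suppose that $\rk S=3$. The claim is the vanishing of the analytic section $w_1\wedge w_2\wedge w_1$ of $\Lambda^2S\otimes\Lambda^2S$. So it suffices to prove it at points $x$ of the collar where $d\rho\ne0$ and $\Omega\ne0$. At such a point we must find $e\in\Pi\setminus\R\bar\ell$ with $w_2(e,e)=0$.

Along the arc from $x$, Lemmas~\ref{lem:growth} and~\ref{lem:splitting} give $u^j\lesssim|b(u)w_1|\lesssim u^d$. So $d\le j$, and hence $d=j$. Then $U\bar\ell=u^j\,\overline{Y\ell}$ is bounded. By Lemmas~\ref{lem:top} and~\ref{lem:jets}, there is a nonzero nilpotent endomorphism $N$ of $S_x^*$ which annihilates $\bar\ell$, $w_1$, $w_2$ and $w_3$. In particular, its image lies in the plane $\Pi$.

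If $N|\Pi\ne0$, pick $e\in\Pi$ with $Ne=\bar\ell$. Then
\[
0=w_3(Ne,e,e)+w_3(e,Ne,e)+w_3(e,e,Ne)=-6w_2(e,e).
\]
If $N|\Pi=0$, pick $e'\notin\Pi$ and put $e=Ne'\ne0$. Then
\[
w_2(e,e)=-w_2(e',Ne)=0,\qquad w_2(e,e')+w_2(e',e)=0 .
\]
The second equation and \eqref{eq:euler} show that $e\notin\R\bar\ell$, because $w_1(e')\ne0$. The claim follows.

Now let $v\in\cL^\perp$ project to a vector tangent to a regular level set. Then $\bar v\in\Pi$, so $\nabla_vw_1=w_2(\bar v,\cdot)$ vanishes on $\Pi$ and is a multiple of $w_1$. In other words, the section $[w_1]$ of the compact bundle $\mathbb P(\cT)$ is horizontal along the regular level sets. So its derivative along them is uniformly bounded.

This section lies in $\mathbb P(S\cap\cL^\perp)$. By Lemma~\ref{lem:jets}, $S\cap\cL^\perp$ is a vector bundle over all of $M$, and it meets $\cL$ trivially. So there is a smooth map from the compact manifold $\mathbb P(S\cap\cL^\perp)$ to $\mathbb P(T^*M)$, which sends $[w_1]$ to $[d\rho]$. Therefore $[d\rho]$ has uniformly bounded derivative along the regular level sets.
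\end{proof}

The next lemma is a variant of the argument by which Zeghib \cite{Zeghib} extends families of geodesic hypersurfaces to foliations.

\begin{lemma}\label{lem:topology}
A compact simply connected analytic manifold carries no nonconstant analytic function whose regular level sets have uniformly bounded second fundamental forms.
\end{lemma}

\begin{proof}
Suppose that it does. The function has finitely many critical values, so the regular level sets have dense union. Work in finitely many coordinate charts. About each of its points, a regular level set contains the graph of a function on a ball of fixed radius in its tangent hyperplane, with a fixed bound on second derivatives.

Take two such graphs, through points at distance $\varepsilon$, with angle $\theta$ between the tangent hyperplanes. If $\theta^2/\varepsilon$ exceeds a fixed constant, the intermediate value theorem shows that the graphs meet at distance $O(\varepsilon/\theta)$. Their tangent hyperplanes are still distinct there. This cannot happen for regular level sets. Hence $\theta=O(\sqrt\varepsilon)$, and the tangent hyperplanes extend to a continuous hyperplane field on the manifold.

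By simple connectivity, this field can be cooriented. Choose a smooth vector field positively transverse to it. Closing up a nearly periodic segment of a recurrent orbit gives a positively transverse loop. After a small perturbation, the loop meets a regular level set. That level set is a closed cooriented hypersurface, and all its intersections with the loop are positive. So the loop is not null homotopic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
It suffices to treat $A=\exp\fa$ with $\fa$ maximal abelian. Lemmas~\ref{lem:nonconstant}, \ref{lem:levels} and~\ref{lem:topology} contradict one another, so every generic orbit $Ax$ is compact.

Write $A=\mathbb T\times\R^k$ with $\mathbb T$ a torus. By (R2), the stabilizer $A_x$ has finitely many components. Its identity component is therefore cocompact, and projects onto $\R^k$. So $A=\mathbb TA_x$. Choose a $\mathbb T$-invariant metric in the conformal class. By \eqref{eq:unipotent}, every element of $A$ has conformal factor $1$ at $x$ for this metric. Such points $x$ are dense, so $A$ preserves the metric.
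\end{proof}

It remains to pass from abelian subgroups to the whole conformal group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $M$ be simply connected and not conformally flat. By (R2), $G$ has a maximal compact subgroup $K$, with $G=KG^0$. Choose a $K$-invariant analytic metric $g$ in the conformal class, and write $\lambda(b,x)$ for the conformal factor of $b$ at $x$. We show that $G^0$ preserves $g$.

The group $G^0$ is the product of $K^0$ and finitely many one-parameter subgroups \cite{Iwasawa}. Each of these preserves some metric in the class, by Theorem~\ref{thm:abelian}. So $\lambda$ is bounded on $G^0\times M$. The function
\[
\phi(x)=\sup_{b\in G^0}\lambda(b,x)
\]
is positive, bounded and measurable, and satisfies $\phi(bx)\lambda(b,x)=\phi(x)$. Hence $\phi^n\operatorname{vol}_g$ is a finite $G^0$-invariant measure.

Apply Proposition~\ref{prop:integrals} with $\fb=0$. On an open $G^0$-invariant set of full measure, the $G^0$-orbits are the components of the fibers of a submersion $(f_1,\dots,f_r)$. Dividing our measure by $|df_1\wedge\dots\wedge df_r|$ gives an invariant measure on each of these orbits. By Fubini's theorem, this measure is finite on $G^0x$ for almost every $x$.

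A homogeneous space of a connected Lie group is compact if it has a finite invariant measure and its stabilizers have finitely many components \cite{Mostow}. A maximal compact subgroup is then transitive on it \cite{Montgomery}. Using (R2), we get $G^0=K^0G^0_x$ for almost every $x$. On $G^0_x$, the function $\lambda(\cdot,x)$ is a bounded homomorphism to the positive reals, so it equals $1$. Thus $\lambda(b,x)=1$ for all $b\in G^0$ and almost all $x$. By continuity, $G$ preserves $g$.

Now let $M$ have finite fundamental group. If $M$ is not conformally flat, the conformal group of its universal cover preserves a metric in the class. This metric descends to $M$ and is preserved by the conformal group of $M$. So an essential $M$ is conformally flat. In that case the developing map is a conformal local diffeomorphism from the compact universal cover to $S^2\times S^q$. It is a covering of a simply connected manifold, and hence a diffeomorphism.
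\end{proof}

\section{Quotients of the Einstein universe}\label{sec:quotients}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
By Theorem~\ref{thm:main}, we need only consider $M=(S^2\times S^q)/\Gamma$, where $\Gamma\subset O(3,q+1)$ is finite and acts freely. After conjugation, $\Gamma\subset O(3)\times O(q+1)$. The conformal group of $M$ is the quotient by $\Gamma$ of the normalizer of $\Gamma$. The centralizer of $\Gamma$ has finite index in this normalizer.

If $\R^3$ and $\R^{q+1}$ have no common irreducible summand, the centralizer preserves both and is compact. So the conformal group of $M$ is compact and preserves a metric in the class.

Otherwise, choose a nonzero $\Gamma$-equivariant linear map $E\colon\R^3\to\R^{q+1}$. The matrix
\[
X=\begin{pmatrix}0&E^{t}\\E&0\end{pmatrix}\in\mathfrak{so}(3,q+1)
\]
commutes with $\Gamma$. It is symmetric and nonzero, so it has a nonzero real eigenvalue. A corresponding eigenvector is null. It defines a fixed point of the flow of $X$ on $M$, at which the conformal factor is not $1$. So this flow preserves no metric in the class.
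\end{proof}

\section{Conclusion}\label{sec:conclusion}

Among compact simply connected analytic manifolds of signature $(2,q)$, the Einstein universe is the only essential one, just as the round sphere is in Riemannian signature. The examples of Frances \cite{Frances} show that Theorem~\ref{thm:main} already fails when the fundamental group is infinite cyclic.

Sections~\ref{sec:prelim} and~\ref{sec:residues} hold in every signature. The hypothesis $p\le2$ enters through the dimension of isotropic subspaces, in Lemma~\ref{lem:stable}, in Lemma~\ref{lem:top}(2) and in the bound $\rk S\le3$. We make no claim that Theorem~\ref{thm:main} extends to $p\ge3$. Analyticity is needed to extend local conformal fields and to define the residues, and we do not know whether Theorem~\ref{thm:main} holds for smooth metrics.

\end{document}
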